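\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dm}{\,\mathrm{d}\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}
\title[Rupture of viscous free films]{Finite-time rupture of free liquid films
with degenerate viscosity coefficients and van der Waals forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Erneux--Davis equations for a free viscous film with inertia,
surface tension and van der Waals attraction, in one and two space dimensions.
They form a compressible Navier--Stokes--Korteweg system whose viscosities are
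proportional to the thickness. We prove that smooth positive periodic data can
rupture in finite time at a single point. We first construct smooth self-similar
profiles for line and point rupture, with the scaling found numerically by
Vaynblat, Lister and Witelski. Working with the logarithm of the thickness, we
then show that these profiles are stable with finite codimension for the full
system, without any symmetry assumption. The minimal thickness vanishes like
$(T-t)^{1/3}$ and the final shape is a cusp $|x|^{2/3}$. In two dimensions, every
smooth film is arbitrarily close in energy to one that ruptures.
\end{abstract}

\maketitle

\section{Introduction}

A thin sheet of liquid with two free surfaces, such as a foam lamella, is
destabilized by the van der Waals attraction between its faces. The standard
long-wave model of this process is due to Erneux and Davis \cite{ED}; see
\cite{How,VLW} for two horizontal dimensions. It reads
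\begin{equation}\label{ED}
\begin{cases}
h_t+\dv(hu)=0,\\[4pt]
(hu)_t+\dv(hu\otimes u)+\nabla P=\dv\mathbb S+\sigma h\nabla\Delta h .
\end{cases}
\end{equation}
We consider periodic solutions with smooth initial data
\begin{equation}\label{data}
(h,u)|_{t=0}=(h_0,u_0),\qquad h_0>0,\qquad x\in\T^n,\quad n=1,2.
\end{equation}
Here $\T^n$ is a torus of any fixed period, $h$ is the thickness, $u\in\R^n$ is
the velocity along the film, and $\sigma>0$ is the surface tension. The van der
Waals pressure and the viscous stress are
\[
P=\tfrac32Ah^{-2},\qquad
\mathbb S=\nu h\big(\nabla u+(\nabla u)^\top\big)+2\nu h\,\dv u\,\mathbb I_n ,
\]
with $A,\nu>0$. After rescaling $t$, $u$ and $h$ we may and do assume $A=4\nu=1$.
Thus \eqref{ED} is a compressible Navier--Stokes--Korteweg system in which both
viscosities are proportional to the density $h$. Rupture of the film is the
formation of vacuum, where the inertia and the viscosity both degenerate.

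When the pressure is increasing and $\sigma=0$, such systems have been studied
extensively. Li--Pan--Zhu \cite{LPZ} and Zhu \cite{Zhu} constructed local regular
solutions with vacuum in the far field by taking $\nabla\log h$ as an unknown.
For the shallow water viscosity, Chen--Zhang--Zhu \cite{CZZ} and
Huang--Meng--Zhang \cite{HMZ} proved that large radial solutions are global in two
dimensions, so that no vacuum forms. Continuation criteria for a class of
one-dimensional models were given in \cite{CDNP}. Implosions, at which the density
becomes infinite, were constructed in \cite{MRRS,BCG} for constant viscosities and
in \cite{CLZ,HG} for viscosities given by small powers of the density. In these
constructions the profile solves the Euler equations and the viscosity is a
perturbation.

When the van der Waals force is absent, Fontelos--Kitavtsev--Taranets \cite{FKT}
proved that a one-dimensional viscous sheet does not rupture. When it is present,
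Vaynblat--Lister--Witelski \cite{VLW,VLW2} found by numerical and asymptotic
methods that line and point rupture occur with
\begin{equation}\label{scal}
h\sim(T-t)^{1/3},\qquad |x|\sim(T-t)^{1/2},\qquad |u|\sim(T-t)^{-1/2}.
\end{equation}
In this regime inertia, viscosity and attraction are in balance and surface
tension is negligible. The closest rigorous work known to us is that of
Peschka--M\"unch--Niethammer \cite{PMN}, who analyzed self-similar rupture in a
one-dimensional model with neither inertia nor surface tension. To our knowledge,
it has not been proved that any smooth solution of \eqref{ED} ruptures, nor that
the profiles behind \eqref{scal} exist. In this paper we prove both statements,
for $n=1$ and $n=2$.

Throughout, $\langle r\rangle=(1+r^2)^{1/2}$, and $f\approx g$ means
$C^{-1}g\le f\le Cg$. On the torus, $|x|$ is the distance to $0$. We write
$\nabla^kf$ for the full tensor of derivatives of order $k$, with its Euclidean
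norm.

Our starting point is the reformulation of \cite{LPZ,Zhu}. Put $\beta=\log h$ and
$\psi=\nabla\beta$. Dividing \eqref{ED} by $h$ gives
\begin{equation}\label{log}
\begin{cases}
\beta_t+u\cdot\psi+\dv u=0,\\[3pt]
\psi_t+\nabla(u\cdot\psi)+\nabla\dv u=0,\\[3pt]
u_t+u\cdot\nabla u-3e^{-3\beta}\psi+Lu=\psi\cdot Q(u)+\sigma\nabla\Delta e^\beta,
\end{cases}
\end{equation}
where
\[
Lu=-\tfrac14\Delta u-\tfrac34\nabla\dv u,\qquad
Q(u)=\tfrac14\big(\nabla u+(\nabla u)^\top\big)+\tfrac12\dv u\,\mathbb I_n .
\]
The Lam\'e operator $L$ has constant coefficients, and the degeneracy of the
viscosity appears only through $\psi$. In \cite{LPZ,Zhu} this yields estimates
that do not depend on a lower bound for the density. We use it in the same way
to obtain weighted estimates that remain uniform while $\max h/\min h\to\infty$.

\begin{definition}[\textbf{Regular solutions and rupture}]
A regular solution on $[0,T)$ is a solution
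$(h,u)\in C^\infty([0,T)\times\T^n)$ of \eqref{ED}--\eqref{data} with $h>0$.
It ruptures at $(T,x_0)$ if $h(t,\cdot)$ converges uniformly, as $t\uparrow T$,
to a function whose only zero is $x_0$.
\end{definition}

Our first result provides the profiles.

\begin{theorem}[\textbf{Existence of self-similar profiles}]\label{th1}\ \\
Let $n=1$ or $2$. There are a smooth radial function $H>0$ and a smooth vector
field $U(y)=q(|y|)y$ on $\R^n$ such that
\begin{equation}\label{ss}
h^\sharp=(T-t)^{1/3}H\Big(\frac{x}{\sqrt{T-t}}\Big),\qquad
u^\sharp=(T-t)^{-1/2}U\Big(\frac{x}{\sqrt{T-t}}\Big)
\end{equation}
solves \eqref{ED} with $\sigma=0$ for $t<T$. Moreover, $q>0$, $H$ is strictly
increasing in $|y|$, and for some $H_\infty>0$ and all $j\ge0$,
\begin{equation}\label{symb}
\begin{gathered}
H=H_\infty|y|^{2/3}\big(1+O(|y|^{-2})\big)\quad\text{as }|y|\to\infty,\\
|\nabla^jU|+|\nabla^{j+1}\log H|\le C_j\langle y\rangle^{-1-j}.
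\end{gathered}
\end{equation}
\end{theorem}

These profiles can be inserted into any smooth film. Fix smooth $h_*>0$ and $u_*$
on $\T^n$. Fix a smooth cutoff $0\le\chi\le1$ that is supported in a small ball
around $0$ and equals $1$ near $0$. Define
\begin{equation}\label{bar}
\log\bar h=\chi\log h^\sharp+(1-\chi)\log h_*,\qquad
\bar u=\chi u^\sharp+(1-\chi)u_* .
\end{equation}

\begin{theorem}[\textbf{Finite-time rupture}]\label{th2}\ \\
Let $n=1$ or $2$ and $\sigma>0$. There are constants $\mu,T_0,C>0$, integers
$K,N$, and pairs $(b_i,v_i)\in C_c^\infty(\R^n;\R\times\R^n)$, $1\le i\le N$,
with the following property. For each $T\in(0,T_0]$ there is $\epsilon_T>0$ such
that, for all smooth $(\beta',u')$ with
$\|(\beta',u')\|_{H^{K+1}(\T^n)}\le\epsilon_T$, one can find $\alpha\in\R^N$ with
$|\alpha|\le CT^\mu$ for which the data
\begin{equation}\label{init}
\begin{aligned}
\log h_0&=\log\bar h(0,x)+\beta'+\sum_{i=1}^N\alpha_i\,b_i(x/\sqrt T),\\
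u_0&=\bar u(0,x)+u'+T^{-1/2}\sum_{i=1}^N\alpha_i\,v_i(x/\sqrt T)
\end{aligned}
\end{equation}
generate a regular solution on $[0,T)$ that ruptures at $(T,0)$. On
$[0,T)\times\T^n$,
\begin{equation}\label{asym}
|\log(h/\bar h)|\le C(T-t+|x|^2)^\mu,\qquad |u-\bar u|\le C(T-t)^{\mu-1/2}.
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{symb} and \eqref{asym}, $h\approx(T-t+|x|^2)^{1/3}$, and
\[
\frac{\min_xh}{(T-t)^{1/3}}\to H(0),\qquad
\sqrt{T-t}\,\max_x|u|\to\max|U|\qquad\text{as }t\uparrow T.
\]
The final shape is $h(T,x)=H_\infty|x|^{2/3}(1+O(|x|^{2\mu}))$. The case $n=2$ is
point rupture. The solutions with $n=1$, viewed on $\T^2$, rupture along a line.
\end{remark}

\begin{remark}
The computations in \cite{VLW} indicate that one profile is stable up to
translations in space and time. We prove only stability with finite codimension,
and we do not prove uniqueness of the profile. The results concern the model
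\eqref{ED}; its long-wave derivation ceases to apply very close to rupture.
\end{remark}

\begin{remark}
Several ideas in the proof come from earlier work. That regularity at the
stagnation point selects a discrete set of profiles was observed in
\cite{BLS,VLW}. Shooting between two consecutive resonances is used for Euler
profiles in \cite{MRRS,BCG}. From those papers we also take the outline of the
stability argument: damping of high derivatives, a compact remainder, and
Brouwer's theorem. In our problem the viscosity is part of the profile equation,
and the perturbation is the capillary term, which has the highest order in the
system.
\end{remark}

Regular solutions dissipate the energy
\[
\mathcal H(h,u)=\frac12\int_{\T^n}\big(h|u|^2+\sigma|\nabla h|^2-h^{-2}\big)\,\dd x .
\]
A sufficiently thick flat film at rest is linearly stable. In two dimensions,
however, there is no energy barrier between such a film and rupture.

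\begin{corollary}[\textbf{Non-existence of an energy barrier}]\label{co}\ \\
Let $n=2$, let $h_*>0$ and $u_*$ be smooth, and let $\epsilon>0$. There are smooth
data $(h_0,u_0)$ with $h_0>0$, equal to $(h_*,u_*)$ for $|x|\ge\epsilon$, such that
\[
\|h_0-h_*\|_{H^1}+|\mathcal H(h_0,u_0)-\mathcal H(h_*,u_*)|<\epsilon
\]
and the solution ruptures at $(T,0)$ for some $T<\epsilon$.
\end{corollary}

Section 2 collects four auxiliary lemmas. Section 3 proves Theorem \ref{th1} by
a shooting argument. Section 4 contains the weighted estimates for \eqref{log}
and the proof of Theorem \ref{th2}. Corollary \ref{co} is proved in Section 5.

\section{Preliminary}

We begin with the local theory.

\begin{lemma}\label{lwp}
Problem \eqref{ED}--\eqref{data} has a unique maximal regular solution, defined
on an interval $[0,T_{\max})$. The time $T_{\max}$ is lower semicontinuous in the
data, and on compact subintervals the solution depends continuously on the data in
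$C^\infty$. If $T_{\max}<\infty$, then $\|\log h\|_{H^5}+\|u\|_{H^4}$ is unbounded
on $[0,T_{\max})$.
\end{lemma}

\begin{proof}
Regard $\beta,\psi,u$ in \eqref{log} as independent unknowns, and write the
capillary force as $\sigma\nabla(e^\beta(\dv\psi+|\psi|^2))$. Add
$\Delta\beta-\dv\psi$ to the right side of the first equation and
$\Delta\psi-\nabla\dv\psi$ to that of the second. Then $\psi-\nabla\beta$ solves
the heat equation, so the constraint $\psi=\nabla\beta$ is preserved, and under
this constraint the added terms vanish.

The principal part of the new second order system depends only on $\beta$. At
frequency $\zeta$ its eigenvalues are $-\lambda|\zeta|^2$, where $\lambda=1$,
$\lambda=\frac14$, or $\lambda^2-\lambda+\sigma e^\beta=0$. In all cases
$\operatorname{Re}\lambda>0$, so the system is parabolic in the sense of
Petrovskii. Such a quasilinear system on a torus has a unique maximal smooth
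solution, which depends continuously on the data and continues as long as its
$C^2$ norm is bounded; see \cite{Am} and \cite[Chapter 15]{Tay}. Since
$H^4\subset C^2$, the lemma follows.
\end{proof}

Next come two weighted inequalities. Given a weight $\phi$, we use the pointwise
notation
\[
[f]_j=\sum_{i=0}^j\phi^i|\nabla^if| .
\]

\begin{lemma}\label{wt}
Let the domain be $\R^n$, or a torus of period at least $C_1^{-1}\sup\phi$, with
$n\le2$. Assume $\phi\ge1$ and $|\nabla\phi|\le C_1$. For $\gamma\in\R$, $k\ge1$,
$j\ge0$ and $\epsilon>0$,
\begin{align}
\int\phi^\gamma[f]_{k-1}^2\,\dd y&\le\epsilon\int\phi^{\gamma+2k}|\nabla^kf|^2\,\dd y
+C_\epsilon\int\phi^\gamma|f|^2\,\dd y,\label{interp}\\
\sup\phi^{\gamma+n}[f]_j^2&\le C\int\phi^\gamma[f]_{j+2}^2\,\dd y.\label{sob}
\end{align}
The constants depend on $\phi$ and the domain only through $C_1$.
\end{lemma}

\begin{proof}
Let $I_i^2=\int\phi^{\gamma+2i}|\nabla^if|^2\dd y$. Integration by parts gives
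$I_i^2\le CI_{i-1}(I_i+I_{i+1})$, and \eqref{interp} follows by induction. For
\eqref{sob}, apply $H^2\subset L^\infty$ after rescaling the ball of radius
$c\phi(y)$ around $y$, on which $\phi\approx\phi(y)$.
\end{proof}

The third lemma is a version of the Briot--Bouquet theorem with a parameter.

\begin{lemma}\label{bb}
Let $\lambda$ range over a compact set. Let $Y^*(z;\lambda)$ be a vector
polynomial of degree at most two in $z$, and let $F(z,Y;\lambda)$ be holomorphic
near $(0,Y^*(0;\lambda))$, both jointly continuous in all variables. Suppose that
$2z\partial_zY^*-F(z,Y^*)=O(z^3)$ and that the eigenvalues of
$J=\partial_YF(0,Y^*(0))$ have real part less than $6$. Then
$2z\partial_zY=F(z,Y)$ has a unique holomorphic solution $Y=Y^*+O(z^3)$. It is
defined on a disc independent of $\lambda$ and is continuous in $\lambda$.
\end{lemma}

\begin{proof}
With $Y=Y^*+z^3W$ the equation becomes
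$2z\partial_zW+(6-J)W=G_0+zG_1(z,W)$, where $G_0$ is constant and $G_1$ is
holomorphic. This is equivalent to
\[
W(z)=\frac12\int_0^1\tau^{2-J/2}\big(G_0+\tau zG_1(\tau z,W(\tau z))\big)\,\dd\tau .
\]
The right side is a contraction on a ball of bounded holomorphic functions on a
small disc, uniformly in $\lambda$.
\end{proof}

The last lemma is the spectral splitting for quasi-compact semigroups.

\begin{lemma}\label{semi}
Let $S(s)$ be a strongly continuous semigroup on a separable real Hilbert space,
and let $\lambda>0$. Suppose that $\limsup_j\|S(s)Z_j\|\le e^{-\lambda s}$ for
every $s>0$ and every weakly null sequence of unit vectors $Z_j$. Then there are
$0<\mu_1<\mu_2<\lambda$, a bounded finite rank projection $\mathcal P$ commuting
with $S(s)$, and an inner product on the range of $\mathcal P$, such that
\[
\|S(s)(1-\mathcal P)\|\le Ce^{-\mu_2s},\qquad
(\mathcal Az,z)\ge-\mu_1|z|^2\quad\text{on the range of }\mathcal P .
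\]
Here $\mathcal A$ is the generator of $S(s)$ on that range.
\end{lemma}

\begin{proof}
The hypothesis says that the essential norm of $S(s)$ is at most
$e^{-\lambda s}$. By \cite[Corollary IV.2.11 and Theorem V.3.1]{E-N}, the spectrum
of the generator in $\{\operatorname{Re}\ge-\lambda/2\}$ consists of finitely many
eigenvalues of finite multiplicity, and the growth bound on the complementary
spectral subspace is less than $-\lambda/2$. Let $\mathcal P$ be the spectral
projection, which is real. Choose $\lambda/2<\mu_1<\mu_2$ close to $\lambda/2$,
and an inner product adapted to the Jordan form of $\mathcal A$.
\end{proof}

\section{Existence of the self-similar profiles}

\subsection{The profile equations}
Put $\xi=|y|$, $m=n-1$, and
\[
\omega=\tfrac12+q,\qquad g=\tfrac13-\dv U,\qquad \Pi=H^{-3}.
\]
The continuity equation for \eqref{ss} says that $\xi H'/H=g/\omega$. For a
radial field we have $-LU=\nabla\dv U$ and $(\xi q)'=\frac13-g-mq$, and the radial
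eigenvalue of $Q(U)$ is $\frac13-g-\frac m2q$. Hence \eqref{ss} solves
\eqref{log} with $\sigma=0$ if and only if the following system holds with
$\delta=1$:
\begin{equation}\label{ode}
\begin{cases}
\xi q'=\frac13-g-nq,\\[4pt]
\xi g'=\dfrac g\omega\Big(\frac13-g-\frac m2q+3\Pi\Big)
-\delta\xi^2\Big(\frac q2+\omega\big(\frac13-g-mq\big)\Big),\\[8pt]
\xi\Pi'=-3g\Pi/\omega .
\end{cases}
\end{equation}
Replacing $\xi$ by $\sqrt\delta\,\xi$ turns a solution for the value $1$ into a
solution for the value $\delta>0$.

We look for solutions that are analytic in $z=\xi^2$, with
$(q,g,\Pi)(0)=(q_0,0,\Pi_0)$, where $q_0=\frac1{3n}$. Set $\omega_0=\frac12+q_0$
and use the shooting parameter
\[
a=\frac{\frac13-\frac m2q_0+3\Pi_0}{\omega_0}\in(2,4).
\]
Thus $\Pi_0=(5a-2)/18$ for $n=1$, and $\Pi_0=(8a-3)/36$ for $n=2$. At the origin,
the Jacobian of the right side of \eqref{ode} has eigenvalues $-n$, $a$ and $0$.
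Write $g=g_1z+g_2z^2+\cdots$, and similarly for $q$ and $\Pi$. For $\delta=1$,
comparison of coefficients gives
\begin{equation}\label{c1}
g_1=\frac{q_0(1+q_0)}{a-2},\qquad q_1=-\frac{g_1}{n+2},\qquad
\Pi_1=-\frac{3\Pi_0g_1}{2\omega_0},
\end{equation}
and
\begin{equation}\label{c2}
(4-a)g_2=\Theta(a):=g_1\left[\frac{g_1}{\omega_0}
\Big(\frac{a+m/2}{n+2}-1-\frac{9\Pi_0}{2\omega_0}\Big)+\frac{4\omega_0}{n+2}\right].
\end{equation}
The coefficients $q_2$ and $\Pi_2$ are linear combinations of $g_2$ and $g_1^2$,
with coefficients continuous in $a\in[2,4]$. By Lemma \ref{bb} there is a local
solution for each $a\in(2,4)$, and it depends continuously on $a$. Note that
$g_1>0$. At $a=4$, formula \eqref{c2} gives
\begin{equation}\label{sign}
\begin{aligned}
n=1:&\quad \Theta(4)=\tfrac29\big(-\tfrac4{15}\cdot\tfrac{76}{15}+\tfrac{10}9\big)
=-\tfrac29\cdot\tfrac6{25}<0,\\
n=2:&\quad \Theta(4)=\tfrac7{72}\big(-\tfrac7{48}\cdot\tfrac{85}{16}+\tfrac23\big)
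=-\tfrac7{72}\cdot\tfrac{83}{768}<0 .
\end{aligned}
\end{equation}

\subsection{The shooting argument}
The solution starts in the region $\{q>0,\ g>0\}$. As long as it stays there, we
have $q\le q_0$, $0<\Pi\le\Pi_0$ and $\xi g'\le C(1+\xi^2)(1+g)$, so it does not
blow up. Let $\mathcal I_g$ be the set of $a\in(2,4)$ for which it first leaves
the region through $g=0$. Define $\mathcal I_q$ in the same way with $q=0$.

\begin{lemma}\label{open}
The sets $\mathcal I_g$ and $\mathcal I_q$ are open and disjoint.
\end{lemma}

\begin{proof}
At a first zero of $q$ we have $q'\le0$, hence $g\ge\frac13$. This proves
disjointness. If $q=q'=0$ there, then $g=\frac13$ and $\xi g'=2\Pi>0$, so
$\xi q''=-g'<0$. This contradicts $q>0$ to the left of that point. Thus $q'<0$.
The argument is valid for every $\delta\ge0$.

At a first zero of $g$ we have $0<q\le q_0$, so $\frac13-mq>0$ and $g'<0$. Both
exits are therefore transversal. Since $g/\xi^2>0$ near $\xi=0$, locally uniformly
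in $a$, both sets are open.
\end{proof}

\begin{lemma}\label{near4}
If $a<4$ is close to $4$, then $a\in\mathcal I_g$.
\end{lemma}

\begin{proof}
Rescale with $\delta=\sqrt{4-a}$. The first two Taylor coefficients of $g$ become
$\delta g_1\to0$ and $\delta^2g_2\to\Theta(4)$, and those of $q$ and $\Pi$
converge as well. By Lemma \ref{bb}, the rescaled solutions converge on a fixed
disc to a solution with $g=\Theta(4)z^2+O(z^3)$. By \eqref{sign} there is a small
$z_1>0$ such that this limit has $g(z_1)<0$ and $q>0$ on $[0,z_1]$. The same then
holds for $a$ close to $4$.
\end{proof}

\begin{lemma}\label{near2}
If $a>2$ is close to $2$, then $a\in\mathcal I_q$.
\end{lemma}

\begin{proof}
Rescale with $\delta=1/g_1\to0$. By \eqref{c1}, \eqref{c2} and Lemma \ref{bb}, the
rescaled solutions converge near $0$ to a solution of \eqref{ode} with $a=2$,
$\delta=0$ and $g=z+O(z^2)$. For this solution $g$ satisfies a linear homogeneous
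equation, so $g>0$ for $\xi>0$. It suffices to show that $q$ has a zero. Indeed,
its first zero is transversal by the proof of Lemma \ref{open}, and it therefore
persists for $a$ close to $2$. Suppose instead that $q>0$ on $[0,\infty)$.

\underline{Step 1}. Let $p=\frac13-g$ and $w=H/H(0)$. Since
$\xi w'/w=g/\omega>0$, we can use $w\ge1$ as the independent variable. Then
$\Pi=\Pi_0w^{-3}$, and \eqref{ode} gives
\[
\frac{\dd}{\dd w}\Big(w\big(p-\tfrac32\Pi\big)\Big)=\frac m2q,\qquad
w\frac{\dd q}{\dd w}=\omega\,\frac{p-nq}{\frac13-p}.
\]
With $\Pi_0=\frac49$ for $n=1$ and $\Pi_0=\frac{13}{36}$ for $n=2$, we obtain
\begin{equation}\label{pw}
p=\frac{2}{3w^3}-\frac1{3w}\quad(n=1),\qquad
p=\frac{13}{24w^3}-\frac5{24w}+\frac1{2w}\int_1^wq\,\dd w'\quad(n=2).
\end{equation}

\underline{Step 2}. For $n=2$ we claim that $q<\frac16w^{-3/2}$ for $w>1$. This
holds near $w=1$, where $q=\frac16$ and $\dd q/\dd w=-\frac13$ by \eqref{c1}. Up
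to a first point of equality, \eqref{pw} gives
\begin{equation}\label{pw2}
p\le\frac{13}{24w^3}-\frac1{24w}-\frac1{6w^{3/2}}\le\frac1{3w^3}.
\end{equation}
At that point $p\le12q^2$ and $q<\frac16$. Since $(p-2q)/(\frac13-p)$ is
increasing in $p$, it follows that
\[
w\frac{\dd q}{\dd w}\le\omega\,\frac{12q^2-2q}{\frac13-12q^2}
=-\frac{3q(1+2q)}{1+6q}<-\frac32q .
\]
This is impossible at a first point of equality. The claim follows, and
\eqref{pw2} holds for all $w$.

\underline{Step 3}. In both dimensions we now have
\[
-\frac1{3w}\le p\le\min\Big\{\frac1{3w^3},\ \frac2{3w^3}-\frac1{24w}\Big\}.
\]
Thus $g\ge\frac13(1-w^{-3})$, which forces $w\to\infty$ as $\xi\to\infty$. Also
$\xi w'/w\le2g\le\frac23+\frac2{3w}$, so $w\le C\xi^{3/4}$ for large $\xi$. Hence
$(\xi^nq)'=\xi^{n-1}p\le-c\xi^{n-7/4}$ for large $\xi$. This gives
$\xi^nq\to-\infty$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
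Since $(2,4)$ is connected, Lemmas \ref{open}--\ref{near2} provide a value
$a\notin\mathcal I_g\cup\mathcal I_q$. The corresponding solution with $\delta=1$
is global and has $q,g>0$. So $H$ is strictly increasing. Analyticity in $\xi^2$
makes $H$ and $U$ smooth on $\R^n$. It remains to prove \eqref{symb}.

\underline{Step 1}. Boundedness. Let $p=\frac13-g<\frac13$. At a point where
$p=-1$, system \eqref{ode} gives $\xi p'\le-\frac13\xi^2+C$. So if $p\le-1$ at
some large $\xi$, then $p\le-1$ from there on. This would give $\xi q'\le-1$,
contradicting $q>0$. Hence $p$ is bounded.

\underline{Step 2}. Decay. Put $D=\xi\partial_\xi$ and
$f=p-mq+\frac q{1+2q}$. Then
\begin{equation}\label{far}
Dq=f-q-\frac q{1+2q},\qquad D\Pi=-\frac{3g}{\omega}\Pi,\qquad
Df=\xi^2\omega f+G(q,f,\Pi),
\end{equation}
where $G$ is smooth for $q>-\frac12$ and $G(0,0,0)=0$. We use the following fact,
obtained by integrating from infinity:
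\begin{quote}
If $F$ is bounded, $F'=\lambda F+O(\xi^{-j})$ with $j\ge0$, and
$\lambda\ge\xi/3$ for large $\xi$, then $F=O(\xi^{-j-1})$.
\end{quote}
It first gives $f=O(\xi^{-2})$. Then $Dq\le-q+C\xi^{-2}$, so $q$ and $p$ are
$O(\xi^{-1})$. Thus $D\Pi=-(2+O(\xi^{-1}))\Pi$ and $\Pi=O(\xi^{-2})$. Now
$G=O(\xi^{-1})$, and the same fact gives $f=O(\xi^{-3})$. Finally
$Dq=-(2+O(\xi^{-1}))q+O(\xi^{-3})$, so $q=O(\xi^{-2})$.

\underline{Step 3}. Derivatives. Suppose $D^i(q,f,\Pi)=O(\xi^{-2})$ for $i\le j$.
By \eqref{far}, $D^{j+1}(q,\Pi)=O(\xi^{-2})$. Moreover $F=D^{j+1}f$ is bounded and
satisfies $DF=(\xi^2\omega+O(1))F+O(1)$. Hence $F=O(\xi^{-2})$, and the bound holds
for all $j$ by induction. Since $D\log H=g/\omega$ is a smooth function of $(q,f)$
that equals $\frac23$ at the origin, \eqref{symb} follows. \qed

\section{Existence of the rupturing solutions}

\subsection{Linearization}
Introduce the similarity variables
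\[
s=-\log(T-t),\qquad y=e^{s/2}x,\qquad \log h=B-\tfrac s3,\qquad u=e^{s/2}V .
\]
Thus $s\ge s_0=-\log T$, and $y$ ranges over the torus $e^{s/2}\T^n$. From now on
$\nabla=\nabla_y$. The operator $\partial_*=\partial_s+\frac y2\cdot\nabla$ is the
derivative in $s$ at fixed $x$, and it satisfies
$\nabla^k\partial_*=(\partial_*+\frac k2)\nabla^k$. System \eqref{log} becomes
\begin{equation}\label{sim}
\begin{cases}
\partial_*B+V\cdot\nabla B+\dv V=\frac13,\\[3pt]
\partial_*V+\frac12V+V\cdot\nabla V+\nabla e^{-3B}+LV
=\nabla B\cdot Q(V)+\nabla\Delta\kappa,
\end{cases}
\end{equation}
where $\kappa=\sigma h=\varepsilon e^B$ and $\varepsilon=\sigma e^{-s/3}$.

Let $(\bar B,\bar V)$ correspond to \eqref{bar}, and put
$\bar\kappa=\varepsilon e^{\bar B}$. These functions of $(s,y)$ do not depend on
$T$. The perturbation $Z=(b,v)=(B-\bar B,V-\bar V)$ satisfies
\begin{equation}\label{lin}
\begin{cases}
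\partial_*b+\bar V\cdot\nabla b+\dv v+v\cdot\nabla\bar B=F_1,\\[3pt]
\partial_*v+\frac12v+Lv=\mathcal M(Z)+F_2,
\end{cases}
\end{equation}
with the linear term
\[
\mathcal M(Z)=-\bar V\cdot\nabla v-v\cdot\nabla\bar V+\nabla\bar B\cdot Q(v)
+\nabla b\cdot Q(\bar V)+3\nabla(e^{-3\bar B}b)
\]
and the sources
\begin{equation}\label{F}
\begin{gathered}
F_1=-v\cdot\nabla b+\mathcal E_1,\qquad
F_2=\mathcal N+\nabla\Delta(\kappa-\bar\kappa)+\mathcal E_2,\\
\mathcal N=-v\cdot\nabla v+\nabla b\cdot Q(v)
-\nabla\big(e^{-3\bar B}(e^{-3b}-1+3b)\big).
\end{gathered}
\end{equation}
Here $-\mathcal E=-(\mathcal E_1,\mathcal E_2)$ is the residual of
$(\bar B,\bar V)$ in \eqref{sim}. We will also use \eqref{lin} on $\R^n$ with
$(\bar B,\bar V)=(\log H,U)$, and we call this the \emph{whole space case}.

Fix $d>0$ such that $\chi=1$ for $|x|\le2d$. Fix a function $\varrho$ that is
smooth and positive on $\T^n\setminus\{0\}$ and equals $|x|$ for $|x|\le2d$. Put
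$r=e^{s/2}\varrho(x)$ on the torus and $r=|y|$ in the whole space case. Our weight
is
\[
\phi=\langle r\rangle\exp\big(\Lambda\langle r\rangle^{-2}\big),
\]
where $\Lambda>0$ is fixed in the next lemma. Write
$\bar D=\partial_*+\bar V\cdot\nabla$, and let $\lambda_{\min}$ be the least
eigenvalue of the symmetric part of $\nabla\bar V$.

\begin{lemma}[\textbf{Estimates for the weight and the background}]\label{bg}\ \\
One can choose $\Lambda$ so that, in the whole space case and on the torus for
large $s$,
\begin{equation}\label{damp}
\tfrac12+\lambda_{\min}-\bar D\log\phi\ge\tfrac12\phi^{-2},\qquad
|\bar D\log\phi-\tfrac12|+|\partial_*\log\phi-\tfrac12|\le C\phi^{-2}.
\end{equation}
Moreover, for all $j\ge0$,
\begin{equation}\label{back}
[\nabla\phi]_j\le C_j,\qquad [\bar V]_j+[\nabla\bar B]_j\le C_j\phi^{-1},\qquad
e^{\bar B}\approx\phi^{2/3}.
\end{equation}
On the torus, $\bar\kappa\le C$ and
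$[\mathcal E_1]_j+\phi[\mathcal E_2]_j\le C_je^{-s/3}$.
\end{lemma}

\begin{proof}
For $|x|\le2d$ and in the whole space case, \eqref{back} follows from
\eqref{symb}. For $|x|\le2d$ we also have $\mathcal E=(0,\varepsilon\nabla\Delta H)$.
For $|x|\ge2d$ we have $\phi\approx e^{s/2}$. There, by \eqref{symb} and the
equations for \eqref{ss}, the functions $\log\bar h$, $\bar u$ and their first
time derivatives are bounded together with all $x$-derivatives. This gives
\eqref{back} and $[\mathcal E_1]_j+\phi[\mathcal E_2]_j\le C_je^{-s}$ in that
region.

Next, $\partial_*r=r/2$, so
\[
\bar D\log\phi=\big(\tfrac12+\varsigma\big)
\Big(\frac{r^2}{\langle r\rangle^2}-\frac{2\Lambda r^2}{\langle r\rangle^4}\Big),
\qquad \varsigma=\frac{\bar V\cdot\nabla r}{r}.
\]
The same formula with $\varsigma=0$ gives $\partial_*\log\phi$. We have
$\varsigma=q>0$ where the background is the profile, and $\varsigma=O(e^{-s})$
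elsewhere. Thus $-\frac14\le\varsigma$ and $|\varsigma|\le C\langle r\rangle^{-2}$.
Since $\nabla U(0)=q_0\mathbb I_n$, we also have
$\lambda_{\min}\ge-Cr^2\langle r\rangle^{-4}$. These constants do not depend on
$\Lambda$. Therefore
\[
\tfrac12+\lambda_{\min}-\bar D\log\phi\ge\frac1{2\langle r\rangle^2}
+\Big(\frac\Lambda2-C\Big)\frac{r^2}{\langle r\rangle^4},
\]
and \eqref{damp} follows for large $\Lambda$.
\end{proof}

For $\eta\in(0,1)$ and $k\ge2$, let $\dd\mathfrak m=\phi^{-n-2\eta}\dd y$. This
measure has uniformly bounded mass. Define
\begin{gather*}
\|Z\|_0^2=\int(b^2+\phi^2|v|^2)\dm,\qquad
\mathcal D_k=\int[v]_{k+1}^2\dm,\\
\|Z\|_k^2=\|Z\|_0^2+\int\big(\phi^{2k}|\nabla^kb|^2+\phi^{2k+2}|\nabla^kv|^2\big)\dm,
\end{gather*}
and let $(\cdot,\cdot)_k$ be the inner product of $\|\cdot\|_k$. With
$[Z]_j=[b]_j+\phi[v]_j$, Lemma \ref{wt} gives, uniformly in $s$,
\begin{equation}\label{emb}
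\|Z\|_k^2\approx\int[Z]_k^2\dm,\qquad [Z]_{k-2}\le C\phi^\eta\|Z\|_k .
\end{equation}

\subsection{A priori estimates}
For a weight $\mathsf w>0$, a vector field $W$ and $D_W=\partial_*+W\cdot\nabla$,
we have
\begin{equation}\label{tr}
\frac12\frac{\dd}{\dd s}\int\mathsf w|f|^2\dd y=\int\mathsf wf\cdot D_Wf\,\dd y
+\frac12\int\mathsf w|f|^2\Big(D_W\log\mathsf w+\frac n2+\dv W\Big)\dd y .
\end{equation}
One integration by parts also gives, for any vector field $f$,
\begin{equation}\label{ibp}
\Big|\int\phi^{2k+2}\nabla^kv\cdot\nabla^kf\dm\Big|
\le\int\big(\sqrt n\,\phi^{k+1}|\nabla^{k+1}v|+C_k[v]_k\big)
\phi^{k+1}|\nabla^{k-1}f|\dm .
\end{equation}

\begin{lemma}[\textbf{Estimates for the linear system}]\label{linest}\ \\
There is $k_0\ge3$, independent of $\eta$, such that the following holds for
$k\ge k_0$. Let $Z$ be a smooth solution of \eqref{lin} with any source
$F=(F_1,F_2)$, either on the torus for large $s$, or in the whole space case with
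Schwartz decay. Then
\begin{equation}\label{linineq}
\frac12\frac{\dd}{\dd s}\|Z\|_k^2+\frac\eta2\|Z\|_k^2+c\,\mathcal D_k
\le C\|\phi^{-1}Z\|_0^2+(Z,F)_k ,
\end{equation}
where $c,C>0$ depend on $k$ and $\eta$.
\end{lemma}

\begin{proof}
The source contributes exactly $(Z,F)_k$, so we omit it. In this proof $C_0$
denotes constants independent of $k$ and $\eta$. We take $C_0$ so large that
\begin{equation}\label{C0}
2|\bar D\log\phi-\tfrac12|+|\dv\bar V|\le C_0\phi^{-2}.
\end{equation}
Put
\[
X=\phi^{k-1}|\nabla^kb|,\qquad Y=\phi^{k+1}|\nabla^{k+1}v|,\qquad
R=\phi^{-1}[b]_{k-1}+[v]_k .
\]

\underline{Step 1}. Apply $\nabla^k$ to the first equation of \eqref{lin}. The $k$
commutator terms in which exactly one derivative falls on $\bar V$, multiplied by
$\nabla^kb$, sum to at least $k\lambda_{\min}|\nabla^kb|^2$. By \eqref{back}, the
other commutator terms and $\nabla^k(v\cdot\nabla\bar B)$ are bounded by
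$C_k\phi^{-k-1}R$. Use \eqref{tr} with $W=\bar V$ and
$\mathsf w=\phi^{2k-n-2\eta}$. By \eqref{damp} and \eqref{C0},
\begin{equation}\label{eb}
\begin{aligned}
&\Big(\frac12\frac{\dd}{\dd s}+\frac\eta2\Big)\int\phi^{2k}|\nabla^kb|^2\dm\\
&\qquad\le\int\Big(-\Big(\frac k2-C_0\Big)X^2+\sqrt n\,XY+C_kXR\Big)\dm .
\end{aligned}
\end{equation}

\underline{Step 2}. Apply $\nabla^k$ to the second equation, and use \eqref{tr}
with $W=0$ and $\mathsf w=\phi^{2k+2-n-2\eta}$. The term $\frac12v$ compensates the
extra factor $\phi^2$ in the weight. After integration by parts, the Lam\'e term
contributes at most $\int(-\frac14Y^2+C_kYR)\dm$. By \eqref{back},
\[
\phi^{k+1}|\nabla^{k-1}\mathcal M(Z)|\le C_0X+C_kR,
\]
because the coefficients of $\nabla^kb$ are $Q(\bar V)$ and $3e^{-3\bar B}$. With
\eqref{ibp} we obtain
\begin{equation}\label{ev}
\begin{aligned}
&\Big(\frac12\frac{\dd}{\dd s}+\frac\eta2\Big)\int\phi^{2k+2}|\nabla^kv|^2\dm\\
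&\qquad\le\int\Big(-\frac14Y^2+C_0XY+C_kR(X+Y+R)\Big)\dm .
\end{aligned}
\end{equation}

\underline{Step 3}. Without differentiating the equations, \eqref{tr} and
\eqref{back} give
\[
\Big(\frac12\frac{\dd}{\dd s}+\frac\eta2\Big)\|Z\|_0^2\le C\int R^2\dm .
\]
Add this to \eqref{eb} and \eqref{ev}. Choose $k_0$ so that $k_0/2\ge C_0$ and,
for $k\ge k_0$, the terms in $X^2$, $XY$ and $Y^2$ sum to at most
$-X^2-\frac18Y^2$. This choice involves only $C_0$. By \eqref{interp},
\[
\int R^2\dm\le\epsilon\int(X^2+Y^2)\dm+C_{\epsilon,k}\|\phi^{-1}Z\|_0^2
\]
for every $\epsilon>0$. Young's inequality now gives \eqref{linineq}.
\end{proof}

From now on we fix
\[
k=k_0,\qquad K=k+3,\qquad \eta=\frac1{10(K+2)} .
\]
To absorb the capillary force we add one derivative of $b$ to the energy:
\[
E=\|Z\|_K^2+\int\Xi^2\dm,\qquad \Xi=\sqrt\kappa\,\phi^{K+1}|\nabla^{K+1}b| .
\]

\begin{lemma}[\textbf{Estimates for the nonlinear system}]\label{nl}\ \\
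Let $Z$ be a smooth solution of \eqref{lin}--\eqref{F} on the torus, for large
$s$, with $\|b\|_{L^\infty}\le1$ and $E\le1$. Then
\begin{gather}
\|F\|_k\le C(E+e^{-s/3}),\qquad
|\partial_*b|\le C(\sqrt E+e^{-s/3}),\label{low}\\
\begin{aligned}
\frac12E'+\frac\eta2E+c\,\mathcal D_K&\le C\|\phi^{-1}Z\|_0^2+Ce^{-s/3}\sqrt E\\
&\quad+C(\sqrt E+\sqrt\varepsilon)(E+\mathcal D_K).
\end{aligned}\label{high}
\end{gather}
\end{lemma}

\begin{proof}
\underline{Step 1}. Products. Consider a product of derivatives of $Z$ of total
order at most $K+2$. Since $K\ge6$, at most one factor has order greater than
$K-2$. We keep the factor of highest order and bound the others by \eqref{emb}.
This costs at most $\phi^{(K+2)\eta}=\phi^{1/10}$. Smooth functions of $b$ are
bounded, and $\kappa\approx\bar\kappa\le C\min\{1,\varepsilon\phi^{2/3}\}$. With
\eqref{back} and $\kappa-\bar\kappa=\bar\kappa(e^b-1)$ we get
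\begin{equation}\label{prod}
\begin{gathered}
[v\cdot\nabla b]_{K-1}+\phi[\mathcal N]_{K-1}\le C\phi^{-19/10}\sqrt E\,[Z]_K,\\
[\kappa-\bar\kappa]_K\le C\varepsilon\phi\,[b]_K .
\end{gathered}
\end{equation}
Together with Lemma \ref{bg}, this gives the first bound in \eqref{low}. The
second follows from the first equation of \eqref{lin} and \eqref{emb}.

\underline{Step 2}. Sources other than capillarity. We apply Lemma \ref{linest}
at order $K$. The residual contributes at most $Ce^{-s/3}\sqrt E$ to $(Z,F)_K$. By
\eqref{ibp} and \eqref{prod}, the term $\mathcal N$ contributes at most
$C\sqrt E\,(E+\mathcal D_K)$.

In $\nabla^K(v\cdot\nabla b)$, the term $v\cdot\nabla\nabla^Kb$ is integrated by
parts, using $\phi^{-1}[v]_1\le C\sqrt E$. The remaining terms are bounded by
$C\phi^{-K}\sqrt E\,[Z]_K$ as in Step 1. Hence $v\cdot\nabla b$ contributes at most
$CE^{3/2}$.

\underline{Step 3}. The capillary force. Its contribution to the zero order part
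of $(Z,F)_K$ is at most $C\varepsilon E$, by \eqref{prod}. For the top order part,
put $\mathsf w=\phi^{2K+2-n-2\eta}$, and let $\partial^I$ run over all ordered
derivatives of order $K$. Write
\[
\Delta\partial^I(\kappa-\bar\kappa)=\dv(\kappa\nabla\partial^Ib)+R_I .
\]
The remainder $R_I$ contains no derivative of $b$ of order $K+2$, and it vanishes
when $b\equiv0$. As in Step 1,
\[
\phi^{K+2}|R_I|\le C\phi^{1/10}\big(\kappa[b]_K+\sqrt\kappa\,\Xi\big)
\le C\sqrt\varepsilon\,\phi\,\big([b]_K+\Xi\big).
\]
Integration by parts gives
\begin{align*}
\int\mathsf w\,\partial^Iv\cdot\nabla\Delta\partial^I(\kappa-\bar\kappa)\,\dd y
&=\int\kappa\,\nabla\dv(\mathsf w\,\partial^Iv)\cdot\nabla\partial^Ib\,\dd y\\
&\quad-\int\dv(\mathsf w\,\partial^Iv)R_I\,\dd y .
\end{align*}
We have $|\dv(\mathsf w\,\partial^Iv)|\le C\phi^{K+1-n-2\eta}[v]_{K+1}$. So the
last integral is at most $C\sqrt\varepsilon\sqrt{E\mathcal D_K}$ in absolute value.
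In the first integral on the right, the terms with a derivative on $\mathsf w$ are
bounded by
\[
C\int\sqrt\kappa\,\phi^{-1}[v]_{K+1}\,\Xi\dm\le C\sqrt\varepsilon\sqrt{E\mathcal D_K}.
\]
Summing over $I$, the capillary force contributes
$J+O(\sqrt\varepsilon\,(E+\mathcal D_K))$, where
\[
J=\int\kappa\,\phi^{2K+2}\,\nabla^{K+1}b\cdot\nabla^{K+1}\dv v\dm .
\]

\underline{Step 4}. Cancellation of $J$. The first equation of \eqref{lin} can be
written as
\[
D_Vb=-\dv v-v\cdot\nabla\bar B+\mathcal E_1 .
\]
By \eqref{sim}, $D_V\log\kappa=-\dv V$. Apply $\nabla^{K+1}$ and use \eqref{tr}
with $W=V$ and the weight $\kappa\mathsf w$. The term $-\dv v$ produces exactly
$-J$.

The weight and the commutator terms containing $\nabla V\,\nabla^{K+1}b$ are
treated as in \eqref{eb}. Replacing $\bar V$ by $V$ changes the rates by
$O(\sqrt E)$. Since $(K+1)/2\ge C_0$, these terms contribute at most
$(-\frac\eta2+C\sqrt E)\int\Xi^2\dm$.

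The other commutator terms and $\nabla^{K+1}(v\cdot\nabla\bar B)$ are bounded by
\[
C\phi^{-K-1}\phi^{-19/10}\big([b]_K+\phi[v]_{K+1}\big).
\]
Because $\sqrt\kappa\le C\sqrt\varepsilon\,\phi^{1/3}$, they contribute at most
$C\sqrt\varepsilon\,(E+\mathcal D_K)$. The residual contributes at most
$Ce^{-s/3}\sqrt E$, since $\kappa\le C$. Thus
\[
\Big(\frac12\frac{\dd}{\dd s}+\frac\eta2\Big)\int\Xi^2\dm
\le-J+C(\sqrt E+\sqrt\varepsilon)(E+\mathcal D_K)+Ce^{-s/3}\sqrt E .
\]
Adding this to \eqref{linineq} at order $K$ proves \eqref{high}.
\end{proof}

\subsection{The linearized flow in the whole space}
Let $\mathcal X$ be the completion of $C_c^\infty(\R^n;\R\times\R^n)$ in the norm
$\|\cdot\|_k$. In the whole space case with $F=0$, system \eqref{lin} is
autonomous. In the variables $(t,x)$ it is a transport equation coupled to a
parabolic Lam\'e system. Its coefficients are smooth, and bounded with all
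derivatives, on every compact time interval before $T$. The usual energy method
with polynomial weights therefore gives a unique Schwartz solution $S(s)Z$ for
Schwartz data $Z$, as well as Duhamel's formula for Schwartz sources.

By \eqref{linineq}, $\|S(s)Z\|_k\le e^{Cs}\|Z\|_k$. Hence $S(s)$ extends to a
strongly continuous semigroup on $\mathcal X$, and
\[
\|S(s)Z\|_k^2\le e^{-\eta s}\|Z\|_k^2+C\int_0^s\|\phi^{-1}S(s')Z\|_0^2\,\dd s' .
\]
Suppose $Z_j\rightharpoonup0$ in $\mathcal X$. For each $s'$, Rellich's theorem
and the decay of $\phi^{-1}$ give $\|\phi^{-1}S(s')Z_j\|_0\to0$. By dominated
convergence the integral above tends to zero. Thus Lemma \ref{semi} applies with
$\lambda=\eta/2$. Let $\mathcal P,\mathcal A,\mu_1,\mu_2$ be as in that lemma, and
fix
\[
\mu\in(\mu_1,\mu_2),\qquad\text{so that}\quad 0<\mu<\eta/2<1/100 .
\]

Let $N$ be the rank of $\mathcal P$. The image of $C_c^\infty$ under $\mathcal P$
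is a dense subspace of the range, and hence is the whole range. So we can choose
$Z_i=(b_i,v_i)\in C_c^\infty$ such that $\mathcal PZ_1,\dots,\mathcal PZ_N$ is an
orthonormal basis of the range. We use this basis to identify the range with
$\R^N$.

Fix $\tilde\chi\in C_c^\infty(\{|x|<2d\})$ with $\tilde\chi=1$ for $|x|\le d$. For
a solution $Z$ on the torus, regard $\tilde Z=\tilde\chi(x)Z$ as a function of
$y\in\R^n$. On the support of $\tilde\chi$, the background and the weight are
those of the whole space case. So $\tilde Z$ solves \eqref{lin} in the whole space
case, with a source $\tilde F$ equal to $\tilde\chi F$ plus commutator terms.

Since $\partial_*\tilde\chi=0$, the commutator terms come only from the spatial
operators. They are supported where $\phi\approx e^{s/2}$. By \eqref{back}, their
size in the notation $[\,\cdot\,]_k$ for pairs is at most $C\phi^{-2}[Z]_{k+1}$.
Under the hypotheses of Lemma \ref{nl} we conclude that
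\begin{equation}\label{loc}
\|\tilde F\|_k\le C(E+e^{-s/3}),\qquad
\|\phi^{-1}Z\|_0\le C\|\tilde Z\|_k+Ce^{-s/2}\sqrt E .
\end{equation}

\subsection{Proof of Theorem \ref{th2}}
Take $s_0$ so large that each $Z_i$ is supported where $\tilde\chi=1$ at time
$s_0$. Let $Z'=(\beta',e^{-s_0/2}u')$, regarded as a function of $y$. Choose
$\epsilon_T$ so small that
\[
\|Z'\|_{K+1}+\|\beta'\|_{L^\infty}\le e^{-\mu s_0}.
\]
For $z$ in the closed unit ball of $\R^N$, take the data \eqref{init} with
$\alpha=e^{-\mu s_0}z-\mathcal P(\tilde\chi Z')$. Put
$\mathsf z(s)=e^{\mu s}\mathcal P\tilde Z(s)$. Then
\begin{equation}\label{start}
\mathsf z(s_0)=z,\qquad
|\alpha|+\sqrt{E(s_0)}+\|b(s_0)\|_{L^\infty}\le Ce^{-\mu s_0}.
\end{equation}

\underline{Step 1}. The bootstrap. We claim that there is $M$ such that the
following holds for all large $s_0$. If the solution exists on $[s_0,s_1]$ and
$|\mathsf z|\le1$ there, then on $[s_0,s_1]$
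\begin{equation}\label{boot}
\sqrt E\le Me^{-\mu s},\qquad \|b\|_{L^\infty}\le1 .
\end{equation}
By continuity it suffices to assume \eqref{boot} and to improve both bounds. In
this step $C$ does not depend on $M$, and $s_0$ is large depending on $M$.

By \eqref{loc},
\begin{equation}\label{Ft}
\|\tilde F\|_k\le C(M^2e^{-2\mu s}+e^{-s/3})\le e^{-3\mu s/2}.
\end{equation}
Duhamel's formula and $\mu<\mu_2$ give
\[
\|(1-\mathcal P)\tilde Z(s)\|_k\le Ce^{-\mu_2(s-s_0)}e^{-\mu s_0}
+C\int_{s_0}^se^{-\mu_2(s-s')}e^{-\mu s'}\dd s'\le Ce^{-\mu s}.
\]
Since $|\mathsf z|\le1$, \eqref{loc} yields $\|\phi^{-1}Z\|_0\le Ce^{-\mu s}$. In
\eqref{high} the factor $\sqrt E+\sqrt\varepsilon$ is as small as we wish, and
$2\mu<\mu+\eta/2<\eta$. Therefore
\[
E'+\Big(\mu+\frac\eta2\Big)E\le Ce^{-2\mu s}.
\]
With \eqref{start} this gives $E\le C_1e^{-2\mu s}$, where $C_1$ does not depend on
$M$. We take $M=2\sqrt{C_1}$. Finally, integrating the second bound in \eqref{low}
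at fixed $x$ gives $\|b\|_{L^\infty}\le C(1+M)e^{-\mu s_0}\le\frac12$. This proves
the claim.

\underline{Step 2}. Choice of $z$. On bounded intervals of $s$, \eqref{boot}
controls $\|\log h\|_{H^5}+\|u\|_{H^4}$. By Lemma \ref{lwp}, the solution therefore
continues as long as $|\mathsf z|\le1$ and $s<\infty$. We have
$\mathsf z'=(\mathcal A+\mu)\mathsf z+e^{\mu s}\mathcal P\tilde F$. When
$|\mathsf z|$ reaches $1$, \eqref{Ft} gives
\begin{equation}\label{out}
\frac12\frac{\dd}{\dd s}|\mathsf z|^2\ge\mu-\mu_1-Ce^{-\mu s/2}>0 .
\end{equation}

Suppose that for every $z$ the curve $\mathsf z$ leaves the closed unit ball at a
finite time $s_*(z)$. By \eqref{out} and Lemma \ref{lwp}, $s_*$ is continuous, and
$s_*(z)=s_0$ for $|z|=1$. Then $z\mapsto\mathsf z(s_*(z))$ is a continuous
retraction of the ball onto its boundary. This contradicts Brouwer's theorem.
Hence for some $z$ the solution exists and satisfies \eqref{boot} for all
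$s\ge s_0$. It is a regular solution on $[0,T)$. If $N=0$, this follows directly
from Step 1.

\underline{Step 3}. Behavior at time $T$. By \eqref{emb}, \eqref{low} and
\eqref{boot},
\[
|v|\le Ce^{-\mu s},\qquad |b|\le C\phi^\eta e^{-\mu s},\qquad
|\partial_*b|\le Ce^{-\mu s}.
\]
The first bound is the estimate for $u$ in \eqref{asym}. If
$\varrho(x)\le e^{-s/2}$, the second gives $|b|\le C(T-t)^\mu$.

Otherwise, put $s_x=\max\{s_0,-2\log\varrho(x)\}\le s$. At time $s_x$ we have
$|b|\le Ce^{-\mu s_x}$ at the point $x$, by the previous case or by \eqref{start}.
Integrating $\partial_*b$ from $s_x$ to $s$ gives
$|b|\le Ce^{-\mu s_x}\le C|x|^{2\mu}$. Since $b=\log(h/\bar h)$, this proves
\eqref{asym}.

The bound on $\partial_*b$ also shows that $b$ converges uniformly in $x$ as
$t\uparrow T$. By \eqref{symb}, $\bar h$ converges uniformly to a function whose
only zero is $0$. Hence the solution ruptures at $(T,0)$. \qed

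\section{Non-existence of an energy barrier in two dimensions}

\begin{proof}[Proof of Corollary \ref{co}]
Let $\ell>0$ be small. In two dimensions there is a smooth cutoff $0\le\zeta\le1$
with $\zeta=1$ for $|x|\le\ell$, $\zeta=0$ for $|x|\ge\ell^{3/4}$, and
$\|\nabla\zeta\|_{L^2}^2\le C/|\log\ell|$. Put
\[
h_\ell=(1-\zeta)h_*+\zeta\,\ell^{2/3}.
\]
Then $h_\ell\to h_*$ in $H^1$ as $\ell\to0$. Since $h_\ell\ge\ell^{2/3}$,
\[
\int_{|x|\le\ell^{3/4}}h_\ell^{-2}\,\dd x\le C\ell^{1/6}.
\]
Hence $\mathcal H(h_\ell,u_*)\to\mathcal H(h_*,u_*)$.

Apply Theorem \ref{th2} with $(h_\ell,u_*)$ in place of $(h_*,u_*)$, with
$(\beta',u')=0$, and with $\chi(x)=\chi_1(x/\ell)$ for a fixed cutoff $\chi_1$
supported in the unit ball. The resulting data equal $(h_\ell,u_*)$ for
$|x|\ge\ell$. For fixed $\ell$ we have $|\alpha|\to0$ as $T\to0$. So we can take
$T\le\ell^2$ so small that, by \eqref{symb} and \eqref{init},
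\[
h_0\approx(T+|x|^2)^{1/3},\qquad
|\nabla_x\log h_0|+|u_0|\le C(T+|x|^2)^{-1/2}\qquad\text{for }|x|\le\ell,
\]
with constants independent of $\ell$. It follows that
\[
\int_{|x|\le\ell}\big(h_0|u_0|^2+h_0^2+|\nabla_xh_0|^2+h_0^{-2}\big)\dd x
\le C\int_{|x|\le\ell}|x|^{-4/3}\dd x\le C\ell^{2/3}.
\]
The same bound holds for $(h_\ell,u_*)$. Taking $\ell$ small proves the corollary.
\end{proof}

\end{document}
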